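\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcounter{thmcounter}
\numberwithin{thmcounter}{section}
\numberwithin{equation}{thmcounter}
\newtheorem{theorem}[thmcounter]{Theorem}
\newtheorem{proposition}[thmcounter]{Proposition}
\newtheorem{lemma}[thmcounter]{Lemma}
\newtheorem{corollary}[thmcounter]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thmcounter]{Definition}
\newtheorem{remark}[thmcounter]{Remark}
\newtheorem{claim}[equation]{Claim}

\newcommand{\nC}{\mathbb{C}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Symbolic powers on varieties of bounded degree]{Symbolic powers on varieties of bounded degree and arbitrary dimension}
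\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorem of Ein--Lazarsfeld--Smith and Hochster--Huneke on symbolic powers fails on singular varieties. We show that on normal complex projective varieties it fails by a factor which is bounded in terms of the degree alone, whatever the dimension and the singularities may be. More precisely, there is a function $h(d)$ such that $\mf{a}^{(h(d)em)}\subseteq\mf{a}^m$ for every ideal of big height $e$ on every such variety of degree $d$. A version holds on arbitrary varieties. If $\mf{a}^m$ is replaced by its integral closure, the best factor lies between $2^{d^{1/3}-3}$ and $d^{7d^4}$.
\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are reduced, irreducible and defined over $\nC$. Let $\mf{a}$ be a nonzero proper ideal sheaf on a variety $X$. Its symbolic power $\mf{a}^{(m)}$ consists of the local sections of $\sO_X$ which belong to $\mf{a}^m$ at every associated point of $\sO_X/\mf{a}$. The largest codimension of such a point is the \emph{big height} of $\mf{a}$. We write $\mf{n}_X$ for the ideal of functions vanishing at all points where $X$ is analytically reducible. Thus $\mf{n}_X=\sO_X$ when $X$ is normal.

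On a nonsingular variety, Ein, Lazarsfeld and Smith \cite{ELS} and Hochster and Huneke \cite{HH} proved that $\mf{a}^{(em)}\subseteq\mf{a}^m$, where $e$ is the big height. Our first result says that the loss caused by singularities is controlled by the degree.

\begin{theorem}\label{t:main}
For every $d\geq1$ there is an integer $h=h(d)$ with the following property. Let $X\subseteq\nP^N$ be a projective variety of degree at most $d$, of any dimension, and let $\mf{a}$ be an ideal sheaf on $X$ of big height $e$. Then for all $m\geq 1$,
$$\mf{a}^{(hem)}\cap\mf{n}_X^{hem}\subseteq\mf{a}^m.$$
In particular, if $X$ is normal then $\mf{a}^{(hem)}\subseteq\mf{a}^m$.
\end{theorem}

The linear dependence on $e$ is needed already for $d=1$ \cite{BH}. In dimension at least two, an auxiliary ideal is needed at every point where $X$ is analytically reducible (Remark \ref{r:branch}).

Earlier results on singular varieties are of two kinds. The first keeps the exponent $em$ and inserts an ideal which vanishes along the whole singular locus. After work of Hochster and Huneke \cite{HH} and Takagi \cite{Tak}, Niu \cite{Niu} proved for radical $\mf{a}$ that $\widehat{\sI}(\mf{j}_X^{m-1})\cdot\mf{a}^{(em)}\subseteq\mf{a}^m$. Here $\mf{j}_X$ is the Jacobian ideal and $\widehat{\sI}$ denotes the Mather--Jacobian multiplier ideal. The second kind has no auxiliary ideal, but a constant which depends on the ring. This is the uniform symbolic topology problem of Huneke, Katz and Validashti \cite{HKV1}, who treated isolated singularities. Polstra \cite{Pol} compared the symbolic powers of two nested primes on a normal variety. Recently Luo and Polstra \cite{LP} solved the problem for singularities of klt type, with a constant depending on the dimension and the $F$-signature.

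Theorem \ref{t:main} gives such a constant on each normal variety, but its main point is that one constant serves all varieties of degree $d$. These do not form a bounded family, as one sees from normal cubic hypersurfaces of growing dimension. In this respect the theorem is an analogue, for symbolic powers, of Stillman's conjecture, which was proved by Ananyan and Hochster \cite{AH}.

The exponent in the geometric nullstellensatz of \cite{EL} and \cite{Niu} is linear in the degree, and one might hope for a similar bound here. Our second result shows that there is not even a polynomial one. Let $\overline{h}(d)$ be the least $h$ for which Theorem \ref{t:main} holds with the integral closure $\overline{\mf{a}^m}$ on the right hand side.

\begin{theorem}\label{t:growth}
For all $d\geq 1$ one has
$$2^{d^{1/3}-3}\leq\overline{h}(d)\leq d^{7d^4}.$$
The lower bound comes from lines through normal surface singularities.
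\end{theorem}

Hence $\log\log\overline{h}(d)$ has the order of $\log d$. The lower bound applies to $h(d)$ as well; we do not give an explicit upper bound for $h(d)$. See Remark \ref{r:linear} concerning a linear bound stated in \cite{Pol}.

The idea for Theorem \ref{t:main} is to extend a section $f$ of a high symbolic power to a section of a symbolic power on the ambient space, where \cite{HH} applies. We first construct, by taking norms, ambient functions which dominate a bounded power of $f$. The extension is then provided by our third result, which removes the Jacobian ideal from the restriction theorem for Mather--Jacobian multiplier ideals. For an ideal $\mf{c}=(c_1,\dots,c_l)$ put $|\mf{c}|=\max|c_i|$. We write $\varphi\lesssim\psi$ if locally $\varphi\leq C\psi$ for some constant $C$.

\begin{theorem}\label{t:ext}
For every $d\geq 1$ there is an integer $H=H(d)$ with the following property. Let $X\subseteq\nC^N$ be an affine variety of degree at most $d$, let $\mf{c}$ be an ideal on $\nC^N$ which does not vanish identically on $X$, and let $t>0$. Then every regular function $f$ on $X$ with $|f|\lesssim|\mf{c}|^{Ht}$ on $X$ belongs to $\sI(\nC^N,\mf{c}^t)\cdot\sO_X$.
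\end{theorem}

Section 2 collects the known facts that we use. Theorem \ref{t:ext} is proved in Section 3. Section 4 contains the proofs of Theorem \ref{t:main} and of the upper bound in Theorem \ref{t:growth}, and Section 5 gives the lower bound.

\section{Multiplier ideals and polynomials of bounded degree}

Let $A$ be the coordinate ring of $\nC^N$. For a prime divisor $E$ over $\nC^N$, let $a(E)$ be its log discrepancy. The multiplier ideal $\sI(\mf{g}^l\mf{c}^t)$ consists of the $\xi\in A$ such that
$$\ord_E\xi+a(E)>l\ord_E\mf{g}+t\ord_E\mf{c}\qquad\text{for all }E.$$
Our reference for these ideals is \cite{Laz}. The next statement comes from pushing forward a Koszul complex from a log resolution; see \cite{EL} and \cite[Section 9.6]{Laz}.

\begin{proposition}\label{p:skoda}
Let $\mf{g}=(g_1,\dots,g_r)$, and let $K_\bullet$ be the Koszul complex of $g_1,\dots,g_r$. Then the subcomplex with terms $\sI(\mf{g}^{r-i}\mf{c}^t)\cdot K_i$, $0\leq i\leq r$, is exact in all degrees, including $0$. Moreover,
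$$\overline{\mf{g}^{m+r-1}}\subseteq\sI(\mf{g}^{m+r-1})\subseteq\mf{g}^m\qquad\text{for }m\geq1.$$
After localizing at a prime of height at most $r$, these inclusions hold for every ideal $\mf{g}$.
\end{proposition}

Now let $X\subseteq\nC^N$ be a variety on which $\mf{c}$ does not vanish identically. Take a log resolution $\pi:Y\to X$ of $\mf{j}_X\cdot\mf{c}\sO_X$, and let $J_{Y/X}$ and $Z$ be the divisors on $Y$ defined by the two factors. The Mather--Jacobian multiplier ideal of \cite{EIM} and \cite{dFD} is
$$\widehat{\sI}(X,\mf{c}^t)=\pi_*\sO_Y(\widehat{K}_{Y/X}-J_{Y/X}-\lfloor tZ\rfloor),$$
where the Mather discrepancy $\widehat{K}_{Y/X}$ is effective. By \cite[Proposition 2.13]{EIM}, this ideal is contained in $\sI(\mf{c}^t)\cdot\sO_X$. We use this in the following form.

\begin{proposition}\label{p:res}
If $f$ is regular on $X$ and $|f|\lesssim|\mf{c}|^t$ on $X$, then $\mf{j}_X\cdot f\subseteq\sI(\mf{c}^t)\cdot\sO_X$.
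\end{proposition}

Recall also that $f\in\overline{\mf{a}}$ if and only if $|f|\lesssim|\mf{a}|$ \cite{LT}. Finally, we need three bounds which do not involve the number of variables.

\begin{proposition}\label{p:bounds}
\begin{itemize}
\item[(1)] \textup{(\cite[Theorem A]{AH}; see also \cite{Sch}.)} There is a function $\Phi(D,\eta)$ such that any form of degree between $2$ and $D$, whose critical locus has codimension less than $\eta$, is a sum of at most $\Phi(D,\eta)$ products of two forms of positive degree.
\item[(2)] \textup{(\cite{CCMPV}.)} The number and the degrees of the minimal generators of the ideal of a nondegenerate projective variety of degree $d$ are bounded in terms of $d$.
\item[(3)] \textup{(\cite{JKS}.)} Let $E_1,\dots,E_q\in A$ have degree at most $d$, where $d\geq2$, and assume that their common zero set $\Sigma$ is not empty. Then $\dist(w,\Sigma)^{d^{2q}}\lesssim\max|E_i(w)|$.
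\end{itemize}
\end{proposition}

\section{Extension of functions from a variety of bounded degree}

To deduce Theorem \ref{t:ext} from Proposition \ref{p:res} we have to divide by an element of $\mf{j}_X$. This calls for an Artin--Rees theorem for multiplier ideals whose constant does not depend on $N$. Our induction is modelled on Huneke's proof of the uniform Artin--Rees theorem \cite{Hun}. Multiplier ideals were applied to such questions in \cite{ELSV}.

We say that a morphism $F:\nC^N\to\nC^s$ is \emph{jet-flat} if it induces a flat morphism on $m$-jets for every $m\geq0$. The following lemma is a variant of the small subalgebra theorem of \cite{AH}; compare also \cite{KZ}.

\begin{lemma}\label{l:small}
Any $D$ polynomials of degree at most $D$ on $\nC^N$ are pullbacks of polynomials of degree at most $D$ under a jet-flat morphism $F:\nC^N\to\nC^s$, where $s$ is bounded in terms of $D$.
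\end{lemma}

\begin{proof}
Start with the list of all homogeneous components of positive degree of the given polynomials, and let $s$ denote the current length of the list. Suppose that a nontrivial linear combination of members of the same degree is zero, or has a nonempty critical locus of codimension less than $s(D+1)$. By Proposition \ref{p:bounds}(1), we can replace one of these members by at most $2\Phi(D,s(D+1))$ forms of lower degree without shrinking the algebra generated by the list. The vector which counts the members of degree $D,D-1,\dots,1$ then drops lexicographically, and each such vector has finitely many possible successors. By K\"onig's lemma, the process ends with a list $F=(F_1,\dots,F_s)$ of bounded length. By homogeneity, the given polynomials have degree at most $D$ in the $F_i$.

The critical locus of a polynomial has dimension at most that of the critical locus of its top degree form. So every nontrivial linear combination of the $F_i$ has a critical locus which is empty or has codimension at least $s(D+1)$. Let $W$ be the cone on which $dF$ has rank less than $s$. If $W$ is empty, then $F$ is smooth and we are done. Otherwise $W$ has codimension greater than $sD$, and a general linear subspace $V$ of dimension $sD$ meets $W$ only in $0$. By Bertini's theorem, any subset of the $F_i|_V$ has independent differentials at its common zeros in $V\setminus\{0\}$.

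We show by induction on $\sum m_i$ that the arcs $\gamma$ in $V$ with $\ord_\gamma F_i\geq m_i$ for all $i$ form a set of codimension at least $\sum m_i$. This is clear for the arcs with $\gamma(0)\neq0$. The other arcs have the form $\gamma(t)=t\gamma'(t)$ with $\ord_{\gamma'}F_i\geq m_i-\deg F_i$. They form a set of codimension at least
$$sD+\sum\max(m_i-\deg F_i,0)\geq\sum m_i.$$
Thus the $s(m+1)$ forms which define $F$ on $m$-jets are a regular sequence on the linear space of jets of $V$. They are therefore a regular sequence on the jets of $\nC^N$, and a homogeneous regular sequence defines a flat morphism.
\end{proof}

Given a jet-flat morphism $F$, we regard $S=\nC[z_1,\dots,z_s]$ as a subring of $A$. For an $A$-module $Q$, a nonzero ideal $\mf{c}$ and $t>0$, put
$$T_i(Q,t)=\Tor_i^A(Q,A/\sI(\mf{c}^t)).$$
There are natural transition maps $T_i(Q,t')\to T_i(Q,t)$ for $t'\geq t$.

\begin{lemma}\label{l:koszul}
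Let $F$ be jet-flat. Let $g_1,\dots,g_r\in S$ be a regular sequence, let $\mf{g}$ be the ideal it generates in $A$, and let $\delta\in S$ be a nonzero $r\times r$ minor of $(\partial g_i/\partial z_j)$. Then for $i\geq1$, the element $\delta$ annihilates the map
$$T_i(A/\mf{g},(r+1)t)\longrightarrow T_i(A/\mf{g},t).$$
\end{lemma}

\begin{proof}
We begin with an estimate on log discrepancies.

\begin{claim}\label{c:disc}
For every divisor $E$ over $\nC^N$ one has $\ord_E\delta+a(E)\geq r\ord_E\mf{g}$.
\end{claim}

\begin{proof}[Proof of claim]
Consider first a divisor over $\nC^s$. Up to sign, $\delta\,dz_1\wedge\dots\wedge dz_s$ is the product of $dg_1\wedge\dots\wedge dg_r$ with some of the $dz_j$. So it is $g_1\cdots g_r$ times a form with at most a simple pole along the divisor, and this gives the inequality on $\nC^s$.

Now let $E$ be a divisor over $\nC^N$, and put $m=\ord_E\mf{g}$ and $j=\ord_E\delta$. We use the computation of contact loci on a log resolution \cite[Theorem 2.1]{ELM}. By the first case, the arcs on $\nC^s$ of order $m$ along $(g_1,\dots,g_r)$ and of order $j$ along $\delta$ form a cylinder of codimension at least $rm-j$. By jet-flatness, the same holds for its preimage under $F$. This preimage contains the cylinder of codimension $a(E)$ associated with $E$.
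\end{proof}

Since $A$ is flat over $S$, the Koszul complex $K_\bullet$ is a resolution of $A/\mf{g}$. A class in $T_i(A/\mf{g},(r+1)t)$ is represented by an element $\zeta\in K_i$ such that the entries $\xi$ of $\partial\zeta$ lie in $\sI(\mf{c}^{(r+1)t})$. These entries also lie in $\mf{g}$. Hence, for every $E$,
$$\ord_E(\delta\xi)+a(E)>(r+1)t\ord_E\mf{c}\quad\text{and}\quad\ord_E(\delta\xi)+a(E)\geq(r+1)\ord_E\mf{g}.$$
Averaging with weights $1/(r+1)$ and $r/(r+1)$ gives $\delta\xi\in\sI(\mf{g}^r\mf{c}^t)$. So $\delta\,\partial\zeta$ is a cycle in the exact complex of Proposition \ref{p:skoda}, and it equals $\partial\zeta'$ for some $\zeta'\in\sI(\mf{c}^t)K_i$. The cycle $\delta\zeta-\zeta'$ is a boundary in $K_\bullet$. Therefore $\delta\zeta$ represents zero in $T_i(A/\mf{g},t)$.
\end{proof}

\begin{definition}
An integer $H\geq 1$ is an \emph{Artin--Rees factor} for $Q$ if the map $T_i(Q,Ht)\to T_i(Q,t)$ is zero for all $i\geq1$, all $\mf{c}\neq0$ and all $t>0$.
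\end{definition}

If $H'$ and $H''$ are such factors for $Q'$ and $Q''$, the long exact sequence shows that $H'H''$ is one for every extension of $Q''$ by $Q'$.

\begin{proposition}\label{p:AR}
Let $I\subseteq A$ be generated by $D$ polynomials of degree at most $D$. Then $A/I$ has an Artin--Rees factor which depends only on $D$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:small}, it is enough to treat the modules $A/JA$, where $F$ is jet-flat, $s$ is fixed, and $J\subseteq S$ is generated by $D$ polynomials of degree at most $D$. Consider the following two moves on ideals $J$ of $S$.
\begin{itemize}
\item[(a)] Choose $b\in S$, and replace $J$ by the two ideals $(J:b)$ and $J+(b)$.
\item[(b)] Choose a regular sequence $g_1,\dots,g_r$ in $J$, a minor $\delta$ as in Lemma \ref{l:koszul}, and $b'\in S$ with $b'J\subseteq(g_1,\dots,g_r)$, such that $b=b'\delta$ is a nonzerodivisor modulo $J$. Replace $J$ by $J+(b)$.
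\end{itemize}
A proper ideal which is not prime admits a move (a) to two strictly larger ideals. A nonzero prime admits a move (b), because at its generic point it is a smooth complete intersection. Hence finitely many moves reduce any ideal to copies of $(0)$ and $(1)$. This is true over any field of characteristic zero.

The number of moves needed is bounded in terms of $s$ and $D$. Indeed, our ideals $J$ are parametrized by an affine space. Given an irreducible closed subset of this space, choose a sequence of moves over its function field. By generic flatness, the finitely many colon ideals and regular sequences involved specialize on a dense open subset. The bound follows by Noetherian induction.

It remains to show that if $\lambda$ moves suffice for $J$, then $(s+1)^\lambda$ is an Artin--Rees factor for $Q=A/JA$. This is clear for $\lambda=0$. In case (a), by flatness, $Q$ is an extension of $A/(J+(b))A$ by $A/(J:b)A$, and we conclude by induction. In case (b), multiplication by $b'$ on $Q$ factors through $A/\mf{g}$. So by Lemma \ref{l:koszul}, $b$ annihilates $T_i(Q,(s+1)t)\to T_i(Q,t)$ for all $t$. Let $H''$ be a factor for $Q/bQ$. A class in $T_i(Q,(s+1)H''t)$ maps to a class in $T_i(Q,H''t)$ which is killed by $b$. As $b$ is a nonzerodivisor on $Q$, that class comes from $T_{i+1}(Q/bQ,H''t)$. Hence it vanishes in $T_i(Q,t)$.
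\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ext}]
By the restriction theorem, we may replace $\nC^N$ by the affine span of $X$. Then $X$ has codimension $c\leq d-1$, and the case $c=0$ is trivial. By Proposition \ref{p:bounds}(2), the ideal $I_X$ has a bounded number of generators of bounded degree. Choose a $c\times c$ minor $b$ of their Jacobian matrix which is nonzero in $R=A/I_X$. By Proposition \ref{p:AR}, the module $R/bR$ has an Artin--Rees factor $H$ depending only on $d$.

Suppose that $|f|\lesssim|\mf{c}|^{Ht}$. Since $b\in\mf{j}_X$, Proposition \ref{p:res} shows that $b$ kills the class of $f$ in $R/\sI(\mf{c}^{Ht})R$. This class therefore comes from $T_1(R/bR,Ht)$, and so it vanishes in $R/\sI(\mf{c}^t)R$.
\end{proof}

Lifting generators to $\nC^N$ and applying Proposition \ref{p:skoda}, we obtain a Brian\c{c}on--Skoda theorem in which the dimension does not appear.

\begin{corollary}
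Let $X$ be a projective variety of degree at most $d$, and let $\mf{a}\neq0$ be an ideal sheaf which is locally generated by $r$ elements. Then $\overline{\mf{a}^{H(d)(m+r-1)}}\subseteq\mf{a}^m$ for all $m\geq1$.
\end{corollary}

\section{Comparison of symbolic and ordinary powers}

The statements to be proved are local, and for $d=1$ they follow from \cite{HH}. So let $X\subseteq\nC^N$ be a nondegenerate affine variety of dimension $n$, degree $d\geq2$ and codimension $c\leq d-1$. Let $\mf{a}$ be an ideal of big height $e$ in $R=A/I_X$, and let $\mf{b}\subseteq A$ be its preimage. The big height of $\mf{b}$ is $e+c\leq de$. By \cite[Theorem 1.1]{HH} we have $\mf{b}^{(dem)}\subseteq\mf{b}^m$ for all $m$. The main step is the following inequality.

\begin{proposition}\label{p:key}
Let $k\geq de$, or let $k\geq1$ be arbitrary if $\mf{a}$ is radical. Put $M=3dk$ and $H_1=d^{6d^4}$. Then every $f\in\mf{a}^{(M)}\cap\mf{n}_X^M$ satisfies
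$$|f|^{H_1}\lesssim|\mf{b}^{(k)}|\qquad\text{on }X.$$
\end{proposition}

We construct elements of $\mf{b}^{(k)}$ as norms along a linear projection. Finite projections were applied to symbolic powers in \cite{HKV2}, and our norms resemble the Chow equations of \cite{Kol}. In this section the constants hidden in $\lesssim$ may depend on $X$, $\mf{a}$, $k$ and $f$. Only the exponents have to be uniform.

Choose general linear coordinates $(x,y)\in\nC^n\times\nC^c$. The projection $p:X\to\nC^n$ is finite of degree $d$, and $|y|/(1+|x|)$ is bounded on $X$. Let $(x,y^1(x)),\dots,(x,y^d(x))$ be the fiber over $x$, listed with multiplicities. This unordered tuple is continuous in $x$.

Taking the reduced discriminant of a general coordinate of $y$, we get a squarefree polynomial $\Delta(x)$ of degree at most $d^2$ such that $p$ is a covering outside $\Delta=0$. Write $x=(x',x_n)$. We may assume that $\Delta$ is monic of degree $\deg\Delta$ in $x_n$. Its discriminant $\Theta(x')$ with respect to $x_n$ is a nonzero polynomial of degree at most $d^4$.

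The next lemma says that a function cannot be much smaller on some sheets of $X$ than on others, provided that the sheets meet at an analytically irreducible point. It is a metric form of Izumi's theorem \cite{Izu}.

\begin{lemma}\label{l:norm}
Put $\beta=d^{20d}$. Let $w$ vary in a compact subset of $X$, let $a=p(w)$, and let $B(\rho)$ denote the polydisc of radius $\rho$ about $a$. Let $U$ be an open and closed subset of $p^{-1}B(\rho)$ containing $w$, and let $f\in R$ satisfy $|f|\leq1/d$ on $U$. Assume that the fiber of $U$ over some point of $B(\rho^{3d^2})$ consists of a single point $z$, and that $X$ is analytically irreducible at $z$. If $\rho$ and $|f(w)|$ are smaller than a constant independent of $w$ and $U$, then
$$\sup_{x\in B(2\rho^2)}\ \prod_{(x,y^i(x))\in U}|f(x,y^i(x))|\geq|f(w)|^\beta.$$
\end{lemma}

\begin{proof}
Choose a disc $D$ about $a_n$, of radius between $\rho^2$ and $2\rho^2$, whose boundary has distance at least $\rho^2/(4d^2)$ from all roots of $\Delta(a',\cdot)$. Let $P'\subseteq\nC^{n-1}$ be the polydisc of radius $\rho^{3d^2}$ about $a'$. Then $|\Delta|\gtrsim\rho^{2d^2}$ on $\{a'\}\times\partial D$, and hence on $P'\times\partial D$. So for $x'\in P'$, the roots of $\Delta(x',\cdot)$ have distance $\gtrsim\rho^{2d^2}$ from $\partial D$.

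\begin{claim}\label{c:conn}
If $x'\in P'$ and $\Theta(x')\neq0$, then $U$ induces a connected covering of $D\setminus\{\Delta(x',\cdot)=0\}$.
\end{claim}

\begin{proof}[Proof of claim]
Every irreducible component of $U\cap p^{-1}(P'\times D)$ maps onto $P'\times D$, and so contains $z$. Thus there is only one component, and the complement $U^\circ$ of $\Delta\Theta=0$ in it is connected. Over $P'\setminus\{\Theta=0\}$ the roots of $\Delta(x',\cdot)$ are distinct and stay away from $\partial D$. So $U^\circ$ is a locally trivial fibration over this base, and the connected components of its fibers form a connected covering of the base. Take $\zeta_0\in D$ so close to $\partial D$ that $\Delta$ has no zero on $P'\times\{\zeta_0\}$. Over this simply connected set, $U$ has a section. Hence the covering formed by the components has a section, and therefore has degree one.
\end{proof}

Let $\mu\leq d$ be the degree of $U$ over $B(\rho)$. Let $\varphi_0=1,\varphi_1,\dots,\varphi_\mu$ be the elementary symmetric functions of the values of $f$ on the fibers of $U$. They are holomorphic on $B(\rho)$ and bounded by $1$. Put $\|\varphi_j\|=\sup_{B(2\rho^2)}|\varphi_j|$ and $\kappa=d^{20}$.

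\begin{claim}\label{c:gap}
Let $1\leq j<\mu$, and let $\epsilon>0$ be small. If $\|\varphi_j\|\geq\epsilon$, then $\|\varphi_i\|\geq\epsilon^\kappa$ for some $i>j$.
\end{claim}

\begin{proof}[Proof of claim]
Put $\tau=4d^6$. We first find a line on which neither $\Theta$ nor $\varphi_j$ is too small. Some derivative of $\Theta$ of order at most $d^4$ is a nonzero constant. By Cauchy's inequality, there is a point $x'_1$ within $\rho^{3d^2}/2$ of $a'$ with $|\Theta(x'_1)|\gtrsim\rho^{3d^6}$. The same estimate holds within $\rho^\tau$ of $x'_1$. Apply the three circles theorem to $\varphi_j$ on the polydiscs of radii $\rho^\tau<4\rho^2<\rho/2$ about $(x'_1,a_n)$. The middle one contains $B(2\rho^2)$, and the weight of the smallest one is $\log(8\rho)/\log(2\rho^{\tau-1})\geq1/\tau$. So there is a point $(x',\zeta_1)$ within $\rho^\tau$ of $(x'_1,a_n)$ at which $|\varphi_j|\geq\epsilon^\tau$. We fix this $x'$. Since $|\Theta(x')|\gtrsim\rho^{3d^6}$, the roots of $\Delta(x',\cdot)$ have mutual distances $\gtrsim\rho^{3d^6}$.

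Next we bound $\varphi=\varphi_j(x',\cdot)$ from below. Let $\alpha_1,\dots,\alpha_\nu$ be its zeros in the disc $D_1$ of radius $\rho^{3/2}$ about $\zeta_1$. Jensen's formula on the disc of radius $\rho/2$ gives $(2\rho^{1/2})^\nu\geq\epsilon^\tau$, and so $\rho^\nu\geq\epsilon^{3\tau}$. Divide $\varphi$ by the Blaschke product of these zeros in $D_1$. The quotient has no zeros, is bounded by $1$, and has modulus at least $\epsilon^\tau$ at the center. By Harnack's inequality its modulus is at least $\epsilon^{2\tau}$ on $D$. Therefore $|\varphi(\zeta)|\geq\epsilon^{2\tau}\prod|\zeta-\alpha_i|$ on $D$. By Cartan's lemma \cite[Lecture 11]{Lev}, the product is at least $\rho^{\tau\nu}$ outside a union $\Omega$ of finitely many closed discs, whose radii have sum at most $6\rho^\tau$. After merging discs, we may assume that they are disjoint. We obtain
$$|\varphi_j(x',\zeta)|\geq\eta:=\epsilon^{4\tau^2}\qquad\text{for }\zeta\in D\setminus\Omega.$$

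Suppose now that $\|\varphi_i\|<\epsilon^\kappa$ for all $i>j$. Over a point of $D\setminus\Omega$, consider the polynomial $\sum(-1)^i\varphi_iY^{\mu-i}$, whose roots are the values of $f$. On the circle $|Y|=\eta/(2d)$, the terms with $i<j$ contribute less than $\frac{\eta}{2}|Y|^{\mu-j}$. So do the terms with $i>j$, because $\kappa>4\tau^2d$ and $\epsilon$ is small. By Rouch\'e's theorem, $\mu-j$ values of $f$ lie inside the circle and $j$ lie outside. Hence the covering of Claim \ref{c:conn} becomes disconnected when $\Omega$ is removed from its base.

However, each disc of $\Omega$ contains at most one root of $\Delta(x',\cdot)$, and contains none if it meets $\partial D$. So the complement of $\Omega$ in the punctured disc $D\setminus\{\Delta(x',\cdot)=0\}$ is connected, and every loop in the punctured disc can be pushed into it. A connected covering therefore remains connected over this complement. This is a contradiction.
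\end{proof}

We may assume that $f(w)\neq0$. Since $f(w)$ is a root of $\sum(-1)^i\varphi_i(a)Y^{\mu-i}$, there is a $j\geq1$ with $|\varphi_j(a)|\geq(|f(w)|/2)^j\geq|f(w)|^\kappa$. At most $d-1$ applications of Claim \ref{c:gap} now give $\|\varphi_\mu\|\geq|f(w)|^{\kappa^d}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
Fix $d^2$ linear forms $u_l$ on $\nC^c$, any $c$ of which are independent. There is a constant $c_0>0$ such that, for each vector $v$, at most $c-1$ of the forms satisfy $|u_l(v)|<c_0|v|$. Since $d(c-1)<d^2$, for any $d$ vectors $v_i$ there is an $l$ such that $|u_l(v_i)|\geq c_0|v_i|$ for all $i$. We call such an $l$ \emph{good} for these vectors.

Let $E_{l,j}(x,y)$ be the $j$-th elementary symmetric function of the numbers $u_l(y-y^i(x))$. It is a polynomial, and by its growth it has degree at most $j$. Choosing $l$ good for the vectors $y-y^i(x)$, we find that
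\begin{equation*}\tag{$*$}
\min_i|y-y^i(x)|^d\lesssim\max_l|E_{l,d}(x,y)|,\qquad\text{and}\qquad E_{l,d}\in I_X\subseteq\mf{b}.
\end{equation*}
In the same way, the common zero set $\Sigma_\mu$ of the $E_{l,j}$ with $j>d-\mu$ is the set of points of $X$ which have multiplicity at least $\mu$ in their fiber. It is defined by at most $d^3$ polynomials, so Proposition \ref{p:bounds}(3) applies with the exponent $L=d^{2d^3}$.

Now consider the norms
$$G_l(x,y;\lambda)=\prod_{i=1}^d\Big(f(x,y^i(x))+\lambda\,u_l(y-y^i(x))^M\Big)\in A[\lambda].$$
We show that each of their coefficients $G\in A$ lies in $\mf{b}^{(2k)}$. Choose $g\in A$ outside the associated primes of $\mf{b}$ such that $gf\in\mf{a}^M$. Let $w=(x,y)\in\nC^N$ be near a zero of $\mf{b}$ at which $g\neq0$. By $(*)$, some point $w^i=(x,y^i(x))$ satisfies $|w-w^i|\lesssim|\mf{b}(w)|^{1/d}$. Hence $|\mf{b}(w^i)|\lesssim|\mf{b}(w)|^{1/d}$, and for $|\lambda|=1$ the $i$-th factor of $G_l$ is $\lesssim|\mf{b}(w)|^{3k}$. The other factors are bounded. Thus $G\in\overline{\mf{b}^{3k}}$ where $g\neq0$. At each associated prime of $\mf{b}$, this ideal is contained in $\mf{b}^{2k}$. For $k\geq de$ this follows from Proposition \ref{p:skoda}. For radical $\mf{a}$ it holds because the powers of the maximal ideal of a regular local ring are integrally closed. So $G\in\mf{b}^{(2k)}$, and all derivatives of $G$ of order at most $k$ lie in $\mf{b}^{(k)}$.

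It remains to prove that at each point of $X$ one of these derivatives is large. We only need to consider points $w=(a,y_w)\in X$ with $f(w)\neq 0$ which are close to a given zero of $\mf{a}$. Then $|f(w)|$ is small. Put
$$\Lambda=7d^4L,\qquad\sigma_0=|f(w)|^{\beta/M},\qquad\sigma_{i+1}=\sigma_i^\Lambda.$$
At most $d-1$ of the distances $|y_w-y^i(a)|$ are nonzero. So there is a $\sigma\in\{\sigma_0,\dots,\sigma_{d-1}\}$ such that none of them lies in $(\sigma^\Lambda,\sigma]$. Let $\mu\geq1$ be the number of these distances which are at most $\sigma^\Lambda$. Then $|E_{l,j}(w)|\lesssim\sigma^\Lambda$ for $j>d-\mu$. Since $\sigma$ is small, $\Sigma_\mu$ is not empty, and there is a point $z\in\Sigma_\mu$ with
$$|z-w|\lesssim\sigma^{\Lambda/L}=\sigma^{7d^4}.$$
As $f\in\mf{n}_X^M$, every zero of $\mf{n}_X$ has distance $\gtrsim|f(w)|^{1/M}\geq\sigma$ from $w$. So $X$ is analytically irreducible at $z$.

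Put $\rho=\sigma^{2d^2}$. If $(x,y)\in X$ and $x\in B(\rho)$, then $|E_{l,d}(a,y)|\lesssim\rho$. By $(*)$, the point $y$ has distance $\lesssim\sigma^{2d}$ from some $y^i(a)$. Hence $|y-y_w|$ is either less than $\sigma/4$ or greater than $\sigma/2$. The points of the first kind form an open and closed subset $U$ of $p^{-1}B(\rho)$. It has degree $\mu$ and contains $z$. Since $z$ has multiplicity at least $\mu$, it is alone in its fiber in $U$. Moreover $p(z)\in B(\rho^{3d^2})$, because $\rho^{3d^2}=\sigma^{6d^4}$.

Lemma \ref{l:norm} now gives a point $x_1\in B(2\rho^2)$ over which the product of the values of $|f|$ on $U$ is at least $\frac12|f(w)|^\beta\geq\frac12\sigma^M$. Put $w_1=(x_1,y_w)\in\nC^N$, and choose $l$ good for the vectors $y_w-y^i(x_1)$. By Jensen's formula, the sum of the moduli of the coefficients of a polynomial $\prod(a_i+\lambda b_i)$ is at least $\prod\max(|a_i|,|b_i|)$. Apply this to $G_l(w_1;\lambda)$, using $a_i$ for the sheets in $U$ and $b_i$ for the others. We get a coefficient $G$ with
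$$|G(w_1)|\gtrsim\sigma^M\cdot\sigma^{M(d-\mu)}\geq\sigma^{dM}=\sigma^{3d^2k}.$$
On the other hand $|w_1-w|\lesssim\sigma^{4d^2}$, so Taylor's formula at $w$ gives
$$|G(w_1)|\lesssim|\mf{b}^{(k)}(w)|+\sigma^{4d^2k}.$$
Since $\sigma$ is small, we conclude that
$$|\mf{b}^{(k)}(w)|\gtrsim\sigma^{dM}\geq|f(w)|^{d\beta\Lambda^{d-1}}.$$
Finally $\Lambda\leq d^{3d^3}$ and $d\beta\leq d^{3d^4}$, so that $d\beta\Lambda^{d-1}\leq H_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $H$ be as in Theorem \ref{t:ext}. Put $t=1/(HH_1)$, $k=2deHH_1m$ and $\mf{c}=\mf{b}^{(k)}$. Let $f\in\mf{a}^{(3dk)}\cap\mf{n}_X^{3dk}$. Proposition \ref{p:key} gives $|f|\lesssim|\mf{c}|^{Ht}$, and hence $f\in\sI(\mf{c}^t)R$ by Theorem \ref{t:ext}. At an associated prime of $\mf{b}$, the ideal $\mf{c}$ agrees with $\mf{b}^k$, so $\sI(\mf{c}^t)$ agrees with $\sI(\mf{b}^{2dem})$. By Proposition \ref{p:skoda},
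$$\sI(\mf{c}^t)\subseteq\mf{b}^{(dem)}\subseteq\mf{b}^m.$$
Thus $f\in\mf{a}^m$. So $h=6d^2HH_1$ works in degree $d$, and we take the maximum over the degrees up to $d$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{t:growth}]
Take $k=deH_1m$, so that $\mf{b}^{(k)}\subseteq\mf{b}^{H_1m}$. By Proposition \ref{p:key}, every $f\in\mf{a}^{(3dk)}\cap\mf{n}_X^{3dk}$ satisfies $|f|\lesssim|\mf{a}|^m$. Hence $\overline{h}(d)\leq3d^2H_1\leq d^{7d^4}$.
\end{proof}

For radical $\mf{a}$, the Zariski--Nagata theorem says that the elements of $\mf{b}^{(k)}$ vanish to order $k$ at every zero of $\mf{b}$. Taking $k=H_1m$ in Proposition \ref{p:key}, we obtain a singular version of that theorem, in which not even $e$ appears.

\begin{corollary}\label{c:ZN}
Let $X$ be a normal projective variety of degree at most $d$. Let $\mf{q}$ be a nonzero radical ideal sheaf, and let $x$ be a closed point of its zero set. Then $\mf{q}^{(d^{7d^4}m)}\subseteq\overline{\mf{m}_x^m}$ for all $m\geq1$.
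\end{corollary}

\begin{remark}\label{r:branch}
It is classical that analytic irreducibility is necessary for a formula without an auxiliary ideal. Let $X$ be affine of dimension at least two, and suppose that two points $x_1\neq x_2$ of the normalization lie over $x$. On the normalization, take an irreducible curve which passes through $x_1$, misses $x_2$, and is not contained in the conductor locus. Let $\mf{q}$ be the ideal of its image. Choose a function $g$ vanishing on the curve with $g(x_2)\neq0$, and a nonzero element $b$ of the conductor. Then $bg^m\in\mf{q}^{(m)}$, while the order of $bg^m$ at $x_2$ does not depend on $m$. So for large $l$, no symbolic power of $\mf{q}$ is contained in $\mf{q}^l$ at $x$.
\end{remark}

\section{Exponential growth on normal surfaces}

The lower bound comes from a family of rational curves which degenerates to the union of the coordinate axes.

\begin{proposition}\label{p:ex}
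For every $k\geq1$ there is a normal affine surface of degree at most $(k+1)^3$, containing a line with ideal $\mf{q}$ and a point of this line with ideal $\mf{m}$, such that
$$\mf{q}^{(2^k)}\not\subseteq\overline{\mf{m}^2}.$$
\end{proposition}

\begin{proof}
In the field $\nC(t,u)$ put
$$x_i=\frac{t^{i+1}}{u-t^i}\quad(0\leq i\leq k),\qquad R=\nC[t,x_0,\dots,x_k].$$
This defines a surface $X\subseteq\nC^{k+2}$. After multiplication by $\prod(u-t^i)$, the functions $1,t,x_0,\dots,x_k$ become polynomials of degree at most $k(k+1)/2+1$ in $t$ and at most $k+1$ in $u$. Intersecting on $\nP^1\times\nP^1$, we get $\deg X\leq(k^2+k+2)(k+1)\leq(k+1)^3$.

For $i<j$ one has the relation
$$(1-t^{j-i})x_ix_j=t^{j-i+1}x_i-tx_j.$$
Put $\ell_j=t+(1-t^j)x_0$ for $j\geq1$. Then $x_j=t^{j+1}x_0/\ell_j$ and $t/\ell_j=1-(1-t^j)x_0/\ell_j$. So $R[1/t]$ is the localization of $\nC[t,x_0]$ at $t\ell_1\cdots\ell_k$. In particular it is regular, and the ratios $x_j/x_0$ are units in it.

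The relations also show that $R/tR$ is a quotient of the coordinate ring of the union of the $x_i$-axes. Let $v_j$ be the order in $t$ after the substitution $u=t^j+t^{j+1}/\xi$, where $\xi$ is an indeterminate. Then $x_j=\xi$, and
$$v_j(t)=1,\qquad v_j(x_i)=1+\max(i-j,0)\quad\text{for }i\neq j.$$
So the center of $v_j$ is the $x_j$-axis. Hence the Cartier divisor $t=0$ is the reduced union of all $k+1$ axes. It follows that $X$ is Cohen--Macaulay and is nonsingular away from the origin. Thus $X$ is normal, and $v_j$ is the order of vanishing along the $x_j$-axis.

Define integers $m_k,\dots,m_1$ recursively, and then $m_0$, by
$$m_j=1+\sum_{i>j}(i-j)m_i\quad(j\geq1),\qquad m_0=-\sum_{j\geq1}m_j.$$
Then $m_j\geq2^{k-j}$ for $j\geq1$. Put $f=t\prod_{i=0}^kx_i^{m_i}$. Since $\sum m_i=0$, the function $f$ is a unit in $R[1/t]$, and
$$v_j(f)=1+\sum_{i>j}(i-j)m_i-m_j.$$
This is zero for $j\geq1$, and it is at least $2^k$ for $j=0$. Hence $f\in\mf{q}^{(2^k)}$, where $\mf{q}$ is the ideal of the $x_0$-axis.

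Finally, let $v$ be the order in $t$ after the substitution $u=t^k\xi$. Then $v(t)=v(x_i)=1$ for all $i$, and so $v(f)=1$. Therefore $f\notin\overline{\mf{m}^2}$, where $\mf{m}$ is the ideal of the origin.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t:growth}]
We may assume that $d\geq8$. Take $k=\lfloor d^{1/3}\rfloor-1$, and let $X$ be the projective closure of the surface in Proposition \ref{p:ex}. The ideal $\mf{n}_X$ is trivial at the origin. The case $e=1$, $m=2$ then gives $2\overline{h}(d)>2^k>2^{d^{1/3}-2}$.
\end{proof}

\begin{remark}\label{r:linear}
For nested primes $\mf{p}\subseteq\mf{q}$ on a projectively normal variety of degree $d$, the inclusion $\mf{p}^{(dm+1)}\subseteq\mf{q}^{(m)}$ is stated in the arXiv version of \cite[Main Theorem 1]{Pol}. This would be much stronger than Corollary \ref{c:ZN}, but it does not hold as stated. Consider the surface $z(x+y^3)+x^4=0$. Its closure in $\nP^3$ is a quartic with only two singular points, so it is projectively normal. Along the line $\mf{p}=(x,y)$, the function $x$ has order $3$, and hence $x+y^3=-x^4/z$ has order $12$. This function does not lie in $(x,y,z)^2$. So $\mf{p}^{(9)}\not\subseteq(x,y,z)^2$. We have not used any result of \cite{Pol}.
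\end{remark}

\end{document}
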